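\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\G{\Gamma}
\def\wh{\widehat}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\Aut}{Aut}

\title{Simplicial volume is not a profinite invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $n=6$ and for every $n\ge 8$ we construct closed aspherical $n$-manifolds $M_1,M_2,\dots$ whose simplicial volumes tend to infinity, although their fundamental groups are residually finite, are good in the sense of Serre, and all have the same profinite completion. In particular, the finite quotients of the fundamental group of an aspherical manifold determine neither its simplicial volume nor its stable integral simplicial volume.
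\end{abstract}

\maketitle

The {\em simplicial volume} $\|M\|$ of a closed, connected, oriented manifold $M$ is the infimum of $\sum|a_i|$ over the real singular cycles $\sum a_i\sigma_i$ that represent its fundamental class \cite{gromov}. If $M$ is aspherical then $\|M\|$ depends only on $\pi_1M$. When this group is residually finite, one can ask whether $\|M\|$ depends only on the profinite completion $\wh{\pi_1M}$, or equivalently \cite{DFPR} on the set of finite quotients of $\pi_1M$. For hyperbolic manifolds this is the well-known problem of whether finite quotients determine volume. We shall prove that for aspherical manifolds the answer is no, and that the finite quotients do not even provide an upper bound.

Recall that a group $\G$ is {\em good} if $H^*(\wh\G;A)\to H^*(\G;A)$ is an isomorphism for every finite $\G$-module $A$.

\begin{thmA}\label{t:main}
Let $n=6$ or $n\ge 8$. There exist $\varepsilon>0$ and closed, orientable, smooth, aspherical $n$-manifolds $M_1,M_2,\dots$ such that:
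\begin{enumerate}
\item each $\pi_1M_k$ is residually finite and good;
\item the profinite completions $\wh{\pi_1M_k}$ are all isomorphic;
\item $\|M_k\|\ge \varepsilon k$.
\end{enumerate}
When $n=6$, each $M_k$ is a bundle over the surface of genus $13$ whose fibre is a product of two surfaces of genus $2$.
\end{thmA}

Previous results about volume point the other way. Following Liu's finiteness theorem \cite{liu}, Xu \cite{xu} has shown that hyperbolic $3$-manifolds of finite volume are distinguished from one another by the finite quotients of their fundamental groups. Together with the work of Wilton and Zalesskii \cite{WZ}, this gives a positive answer in dimension $3$. Kammeyer, Kionke and K\"ohl \cite{KKK} proved the profinite invariance of covolume for irreducible lattices with the congruence subgroup property in a given Lie group of higher rank. For aspherical manifolds with good fundamental group, the completion determines the homology of all finite covers, and Hughes and Ng \cite{HN} have shown that it determines the unoriented cobordism class. On the negative side, it is known that second bounded cohomology \cite{EK} and stable commutator length \cite{FF} are not profinite invariants of groups, but these results do not address the norm of a fundamental class. To my knowledge, the question for simplicial volume has remained open.

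Theorem \ref{t:main} also settles the corresponding question for stable integral simplicial volume, minimal volume entropy and minimal volume. It shows too that $\|M\|$ cannot be bounded above in terms of the homology of the finite covers of $M$ (Section \ref{s:covers}). A variation on the construction shows that no algorithm can estimate the simplicial volume of aspherical $6$-manifolds to within a bounded factor (Section \ref{s:comp}).

The proof relies on the following theorems of Mosher and Mineyev.

\begin{thmA}\label{t:quoted}
\leavevmode
\begin{enumerate}
\item \cite{mosher} Let $S$ be a closed orientable surface of genus at least $2$. The group of orientation-preserving mapping classes of $S$ contains free subgroups of every finite rank whose preimage in $\Aut(\pi_1S)$ is word-hyperbolic.
\item \cite{mineyev} If a word-hyperbolic group $G$ acts by linear isometries on a real Banach space $V$, then for $i\ge2$ every class in $H^i(G;V)$ is represented by a bounded cocycle.
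\end{enumerate}
\end{thmA}

The monodromies of our bundles take values in a fibre product $P<F\times F$, where $F$ is a free group mapping onto an infinite group $Q$ with no non-trivial finite quotients. This is the subgroup that Platonov and Tavgen \cite{PT} used in their work on Grothendieck's problem. Because $P$ is profinitely dense in $F\times F$, the monodromies become equivalent in every finite quotient. Because the two projections $P\to F$ induce the same action on $\ell^2(Q)$, we can multiply bounded classes with coefficients in $\ell^2(Q)$, and the product distinguishes the bundles.

The closest precedent for the first step is the work of Piwek \cite{piwek}, who obtained profinitely isomorphic groups $N\rtimes F_m$ from inequivalent monodromies of a free group. Lemma \ref{l:slide} is an explicit instance of the stable equivalence of homomorphisms from surface groups studied by Livingston \cite{liv} and by Dunfield and Thurston \cite{DT}. What matters here is that the genus does not depend on the finite quotient.

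\section{The Construction}\label{s:constr}

We write $[a,b]=aba^{-1}b^{-1}$. Throughout this section, $Q$ is a finitely presented group with no non-trivial finite quotients. We fix a free group $F$ with basis $f_0,\dots,f_d$ and an epimorphism $F\to Q$, written $f\mapsto\bar f$, such that $\bar f_0=1$. The kernel $R$ is the normal closure of a finite set $\{r_1,\dots,r_l\}$. Let
$$P=\{(h_1,h_2)\in F\times F\mid \bar h_1=\bar h_2\}.$$
The following facts are standard; cf.~\cite{mih, PT}.

\begin{lemma}\label{l:dense}
$P$ is generated by the $m=d+1+l$ elements $(f_i,f_i)$ and $(r_j,1)$. If $\lambda$ is a homomorphism from $F\times F$ to a finite group, then $\lambda(P)=\lambda(F\times F)$.
\end{lemma}

\begin{proof}
$P$ is the product of $R\times 1$ and the diagonal subgroup, and $R\times1$ is generated by the conjugates of the $(r_j,1)$ under the diagonal. The group $\lambda(F\times1)/\lambda(R\times1)$ is a finite quotient of $Q$, so it is trivial. The same holds in the second factor, and $R\times R\subset P$.
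\end{proof}

Let $\Sigma$ be the closed oriented surface of genus $g=m+3$, with fundamental group
$$\pi=\<a_1,b_1,\dots,a_g,b_g\mid [a_1,b_1]\cdots[a_g,b_g]\>.$$
A list $(x_1,y_1;\dots;x_g,y_g)$ of {\em commuting} pairs in a group $A$ defines a homomorphism $\pi\to A$ by $a_i\mapsto x_i$ and $b_i\mapsto y_i$. We call two homomorphisms (or lists) {\em equivalent}, and write $\sim$, if they differ by precomposition with an automorphism of $\pi$.

\begin{lemma}\label{l:moves}
Each of the following moves takes a list of commuting pairs to an equivalent list of commuting pairs:
\begin{enumerate}
\item[(i)] permuting the pairs;
\item[(ii)] replacing a pair $(x,y)$ by $(x,yx^{\pm1})$ or by $(xy^{\pm1},y)$;
\item[(iii)] replacing two pairs $(x,y;\,u,z)$ by $(x,uy;\,u,zx)$ or by $(x,u^{-1}y;\,u,zx^{-1})$, provided that $x$ commutes with $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
It is clear that the new pairs commute. Let $a,b,c,d$ stand for $a_i,b_i,a_{i+1},b_{i+1}$. An automorphism of the free group on these four letters that fixes $[a,b][c,d]$ induces an automorphism of $\pi$ fixing the remaining generators.

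For (i), use $(a,b,c,d)\mapsto(scs^{-1},sds^{-1},a,b)$ with $s=[a,b]$. This interchanges two adjacent commuting pairs. For (ii), use $b\mapsto ba^{\pm1}$ and $a\mapsto ab^{\pm1}$, each of which fixes $[a,b]$.

For (iii), we may assume by (i) that the two pairs are adjacent. Put $s=ba^{-1}b^{-1}c$, so that $[a,b][c,d]=a\cdot s\cdot dc^{-1}d^{-1}$. The substitution
$$(a,b,c,d)\mapsto(a,\ sb,\ scs^{-1},\ ds^{-1})$$
fixes each of $a$, $s$ and $dc^{-1}d^{-1}$. It is therefore invertible (replace $s$ by $s^{-1}$) and it fixes $[a,b][c,d]$. On $(x,y;\,u,z)$ the word $s$ takes the value $x^{-1}u$, so
$$(x,y;\ u,z)\sim(x,\,x^{-1}uy;\ u,\,zu^{-1}x).$$
Since $x$ commutes with $u$ and $y$, one application of (ii) to each pair gives $(x,uy;\,u,zx)$. The second move in (iii) is the inverse of the first.
\end{proof}

\begin{lemma}\label{l:slide}
Let $A$ be a group generated by $t_1,\dots,t_m$, and let $x,u,v\in A$. If $x$ commutes with $u$ and $v$, then
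$$(x,[u,v];\ 1,1;\ 1,1;\ t_1,1;\dots;t_m,1)\ \sim\ (1,1;\ 1,1;\ 1,1;\ t_1,1;\dots;t_m,1).$$
\end{lemma}

\begin{proof}
Move (iii) gives $(1,y;\,t_i,1)\sim(1,t_i^{\pm1}y;\,t_i,1)$, and move (ii) gives $(1,h)\sim(h,h)\sim(h,1)$. So in the presence of the last $m$ pairs we can exchange a pair $(1,1)$ for $(h,1)$, where $h\in A$ is arbitrary, without altering any other pair. We do this in the first and last steps below, and use (iii) in the other four. The last $m$ pairs are omitted from the notation.
\begin{align*}
(1,1;\ 1,1;\ 1,1)&\sim(x,1;\ u,1;\ v,1)\\
&\sim(x,v^{-1};\ u,1;\ v,x^{-1})\\
&\sim(x,u^{-1}v^{-1};\ u,x^{-1};\ v,x^{-1})\\
&\sim(x,vu^{-1}v^{-1};\ u,x^{-1};\ v,1)\\
&\sim(x,uvu^{-1}v^{-1};\ u,1;\ v,1)\\
&\sim(x,[u,v];\ 1,1;\ 1,1).\qedhere
\end{align*}
\end{proof}

We can now describe the manifolds. Let $S$ be the closed oriented surface of genus $2$ and let $N=\pi_1S$. Identify $F$ with a group of mapping classes as in Theorem \ref{t:quoted}(1), and represent each $f_i$ by a diffeomorphism that fixes the basepoint. Since $F$ is free, this defines an orientation-preserving action of $F$ on $S$, and hence an action on $N$. The group
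$$G=N\rtimes F$$
is isomorphic to the preimage of $F$ in $\Aut(N)$, so it is hyperbolic.

From now on, $t_1,\dots,t_m$ are the generators of $P$ from Lemma \ref{l:dense}. Given $w\in F$ and an integer $k\ge1$, put
$$r=[f_0,w]\in R,\qquad x=(r^k,1)\in P,\qquad y=(1,r)\in P.$$
As $x$ and $y$ commute, we can define homomorphisms $\pi\to P$ by
\begin{align*}
\rho_{k,w}&=(x,y;\ 1,1;\ 1,1;\ t_1,1;\dots;t_m,1),\\
\rho_{*}&=(1,1;\ 1,1;\ 1,1;\ t_1,1;\dots;t_m,1).
\end{align*}
Let $\pi$ act on the universal cover $\widetilde\Sigma$ by deck transformations and on $S\times S$ through $\rho_{k,w}$, and define
$$M_{k,w}=(\widetilde\Sigma\times S\times S)/\pi.$$
This is a smooth bundle over $\Sigma$ with fibre $S\times S$, and the basepoint of the fibre gives a section. Thus $M_{k,w}$ is a closed, orientable, aspherical $6$-manifold with fundamental group
$$\G_{k,w}=(N\times N)\rtimes_{\rho_{k,w}}\pi.$$
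We define $M_*$ and $\G_*$ in the same way using $\rho_*$.

\begin{proposition}\label{p:profinite}
For all $k$ and $w$, the group $\G_{k,w}$ is residually finite and good, and $\wh\G_{k,w}\cong\wh\G_*$. If $\bar w=1$ then $\G_{k,w}\cong\G_*$.
\end{proposition}

\begin{proof}
Let $\lambda$ be any homomorphism defined on $F\times F$ such that $\lambda(1,w)\in\lambda(P)$. The elements $\lambda(x)$, $u=\lambda(1,f_0)$ and $v=\lambda(1,w)$ lie in $A=\lambda(P)$. The first commutes with the other two, and $[u,v]=\lambda(y)$. Hence, by Lemma \ref{l:slide},
\begin{equation}\label{e:equiv}
\lambda\circ\rho_{k,w}=\lambda\circ\rho_*\circ\beta\quad\text{for some }\beta\in\Aut(\pi).
\end{equation}
If $\bar w=1$ we can take $\lambda$ to be the identity, and then $(\nu,\gamma)\mapsto(\nu,\beta(\gamma))$ is an isomorphism $\G_{k,w}\to\G_*$.

Now let $w$ be arbitrary. Put $K=N\times N$ and let $K_j$ be the intersection of the subgroups of index at most $j$ in $K$. This is a characteristic subgroup of finite index, so the action of $F\times F$ on $K$ induces a homomorphism $\lambda$ to the finite group $\Aut(K/K_j)$. By Lemma \ref{l:dense} we have $\lambda(1,w)\in\lambda(P)$, so \eqref{e:equiv} gives
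$$\G_{k,w}/K_j=(K/K_j)\rtimes_{\lambda\circ\rho_{k,w}}\pi\ \cong\ (K/K_j)\rtimes_{\lambda\circ\rho_*}\pi=\G_*/K_j.$$
Every homomorphism from $\G_{k,w}$ or $\G_*$ to a group of order at most $j$ kills $K_j$. As $j$ is arbitrary, these two finitely generated groups have the same finite quotients, and therefore isomorphic profinite completions \cite{DFPR}.

The group $\G_{k,w}/K_j$ contains $\pi$ with finite index, so it is residually finite. Since $\bigcap_jK_j=1$, so is $\G_{k,w}$. Finally, surface groups are good, and an extension with good quotient is good if its kernel is good and has a finite classifying space; see \cite[I.2.6]{serre} and \cite[\S3]{GJZ}. Hence $K$ and $\G_{k,w}$ are good.
\end{proof}

\begin{proposition}\label{p:volume}
There is a constant $C>0$, independent of $k$ and $w$, such that $\|M_{k,w}\|\ge 2k/C^2$ whenever $\bar w\ne1$.
\end{proposition}

\begin{proof}
Let $V$ be the real Hilbert space $\ell^2(Q)$, with orthonormal basis $\{\delta_q\mid q\in Q\}$. The group $Q$ acts on $V$ by left translation. The groups $F$, $G$ and $P$ act through their maps to $Q$, where $h=(h_1,h_2)\in P$ has image $\bar h=\bar h_1=\bar h_2$.

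As $F$ is free, there is a unique map $\theta:F\to V$ satisfying
$$\theta(ff')=\theta(f)+\bar f\,\theta(f'),\qquad \theta(f_0)=\delta_1,\qquad\theta(f_i)=0\quad(i\ge1).$$
The restriction of this cocycle to $R$ is a homomorphism, and $\theta(fr'f^{-1})=\bar f\,\theta(r')$ for $f\in F$ and $r'\in R$. Since $r=f_0\cdot wf_0^{-1}w^{-1}$, it follows that
\begin{equation}\label{e:theta}
\theta(r)=\delta_1-\delta_{\bar w},\qquad \theta(r^k)=k(\delta_1-\delta_{\bar w}).
\end{equation}

The group $F$ has cohomological dimension $1$ and acts trivially on $H^2(N;\R)$, so the Lyndon--Hochschild--Serre spectral sequence shows that $H^2(G;\R)\to H^2(N;\R)$ is onto. Choose $e\in H^2(G;\R)$ taking the value $1$ on $[S]$. Writing $p:G\to F$ for the projection, we define
$$\alpha=e\cup p^*[\theta]\in H^3(G;V).$$
By Theorem \ref{t:quoted}(2), $\alpha$ is represented by an inhomogeneous cocycle $c:G^3\to V$ whose values have norm at most some $C>0$. These choices do not involve $k$ or $w$.

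Write $M=M_{k,w}$, $\G=\G_{k,w}$ and $\rho=\rho_{k,w}=(\rho_1,\rho_2)$. For $i=1,2$ there is a homomorphism
$$\phi_i:\G\to G,\qquad \phi_i\big((n_1,n_2),\gamma\big)=(n_i,\rho_i(\gamma)).$$
Since $\rho$ takes values in $P$, the maps $\phi_1$ and $\phi_2$ define {\em the same} orthogonal action of $\G$ on $V$. The inner product is therefore a $\G$-invariant pairing between the coefficient modules of $\phi_1^*\alpha$ and $\phi_2^*\alpha$, and we use it to form the cup product
$$\omega=\phi_1^*\alpha\cup\phi_2^*\alpha\in H^6(\G;\R)=H^6(M;\R).$$
This class is represented by the cocycle
$$(\gamma_1,\dots,\gamma_6)\mapsto\big\<\,(\phi_1^*c)(\gamma_1,\gamma_2,\gamma_3),\ \gamma_1\gamma_2\gamma_3\cdot(\phi_2^*c)(\gamma_4,\gamma_5,\gamma_6)\,\big\>,$$
which is bounded in absolute value by $C^2$. The corresponding singular cocycle on $M$ obeys the same bound. Evaluating it on fundamental cycles, as in \cite[\S1.1]{gromov}, we get
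\begin{equation}\label{e:dual}
|\omega[M]|\le C^2\,\|M\|.
\end{equation}

It remains to calculate $\omega[M]$. The cup product of the two pullbacks of $\theta$ to $P$ is the real $2$-cocycle
$$\kappa(h,h')=\<\theta(h_1),\ \bar h\,\theta(h'_2)\>.$$
Let $\psi:M\to\Sigma$ be the bundle projection. As $e$ has even degree and trivial coefficients,
$$\omega=\phi_1^*e\cup\phi_2^*e\cup\psi^*\rho^*[\kappa].$$
The pullback under $\psi$ of the orientation class of $\Sigma$ is Poincar\'e dual to the fibre $S\times S$, and $\phi_1^*e\cup\phi_2^*e$ takes the value $1$ on the fibre. So, up to sign, $\omega[M]$ is the value of $\rho^*[\kappa]$ on $[\Sigma]$.

Because $\rho$ is given by a list of commuting pairs $(x_i,y_i)$, it factors through the homomorphism induced by collapsing $\Sigma$ to a wedge of $g$ tori. This collapse sends $[\Sigma]$ to the sum of the fundamental classes of the tori, and the image in $H_2(P;\R)$ of the $i$-th of these classes is represented by the bar cycle $[x_i|y_i]-[y_i|x_i]$. Thus
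$$\pm\,\omega[M]=\sum_{i=1}^g\big(\kappa(x_i,y_i)-\kappa(y_i,x_i)\big).$$
For $i>1$ we have $y_i=1$, and the summand vanishes because $\theta(1)=0$. The first pair is $x=(r^k,1)$, $y=(1,r)$. Here $\kappa(y,x)=0$, while \eqref{e:theta} and the hypothesis $\bar w\neq1$ give
$$\kappa(x,y)=\<\theta(r^k),\theta(r)\>=k\,\|\delta_1-\delta_{\bar w}\|^2=2k.$$
Hence $|\omega[M]|=2k$, and the proposition follows from \eqref{e:dual}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{t:main}}]
Take $Q$ to be Higman's group
$$\<q_1,q_2,q_3,q_4\mid q_{i+1}q_iq_{i+1}^{-1}=q_i^2\quad(i\in\Z/4)\>,$$
which is infinite and has no non-trivial finite quotients \cite{higman}. Let $F$ have basis $f_0,\dots,f_4$, with $\bar f_0=1$ and $\bar f_i=q_i$ for $i\ge1$. Then $R$ is normally generated by $f_0$ and the four relators, so $m=10$ and $g=13$. Fix $w\in F$ with $\bar w\ne1$. Propositions \ref{p:profinite} and \ref{p:volume} show that the manifolds $M_k=M_{k,w}$ have the required properties for $n=6$.

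For $n\ge8$, let $X$ be a manifold of dimension $n-6$ that is a product of closed orientable hyperbolic surfaces and closed orientable hyperbolic $3$-manifolds fibring over the circle. Put $M_k=M_{k,w}\times X$. The group $\pi_1X$ is residually finite and good, for the reasons given in the proof of Proposition \ref{p:profinite}. Hence so is $\pi_1M_k$, and its profinite completion is $\wh\G_*\times\wh{\pi_1X}$. Closed hyperbolic manifolds have positive simplicial volume, and $\|Y\times Y'\|\ge\|Y\|\,\|Y'\|$ for all closed oriented $Y$ and $Y'$ \cite{gromov}. Therefore $\|X\|>0$ and $\|M_k\|\ge 2k\|X\|/C^2$.
\end{proof}

\begin{remark}
The construction does not cover dimensions $4$, $5$ and $7$. Also, every $M_k$ has positive simplicial volume, so we have not decided whether the {\em vanishing} of simplicial volume is a profinite invariant of closed aspherical manifolds.
\end{remark}

\section{Finite covers and other volumes}\label{s:covers}

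Restricting to integral cycles in the definition of $\|M\|$ gives the integral simplicial volume $\|M\|_\Z$. The {\em stable integral simplicial volume} $\|M\|_\Z^\infty$ is the infimum of $\|M'\|_\Z/\deg(M'\to M)$ over the finite covers $M'$ of $M$. This invariant is closely tied to the profinite completion: if $\pi_1M$ is residually finite, it equals the integral foliated simplicial volume of $M$ with respect to the action of $\pi_1M$ on $\wh{\pi_1M}$ \cite{FLPS}. But $\|M\|\le\|M\|_\Z^\infty<\infty$, so it takes infinitely many values on the manifolds of Theorem \ref{t:main}.

The same reasoning applies to any finite invariant that controls $\|M\|$ from above. Examples are the integral foliated simplicial volume \cite{FLPS} and, by Gromov's inequalities \cite{gromov}, the minimal volume entropy and the minimal volume. None of these is a profinite invariant of aspherical manifolds with good, residually finite fundamental group.

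An isomorphism $\wh{\pi_1M_k}\cong\wh{\pi_1M_1}$ gives a degree-preserving bijection between the finite covers of $M_k$ and those of $M_1$. Goodness passes to subgroups of finite index \cite[\S3]{GJZ}, so corresponding covers have isomorphic cohomology with coefficients in $\Z/j$ for every $j$. By the universal coefficient theorem, they have isomorphic integral homology in every degree. Thus no function of the Betti numbers and homological torsion of finite covers can bound the simplicial volume of aspherical $n$-manifolds from above when $n=6$ or $n\ge 8$.

\section{Computability}\label{s:comp}

Weinberger \cite[\S2.6]{weinberger} observed that one cannot decide whether an arbitrary closed manifold has zero simplicial volume. A different choice of $Q$ gives a quantitative statement about aspherical manifolds.

\begin{proposition}
There is no algorithm that, for some fixed $L\ge1$, assigns to each triangulated, closed, orientable, aspherical $6$-manifold $M$ a rational number $s(M)$ with
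$$L^{-1}\|M\|-L\ \le\ s(M)\ \le\ L\|M\|+L.$$
This remains true if the input is restricted to manifolds whose fundamental groups are residually finite and have a certain fixed profinite completion.
\end{proposition}

\begin{proof}
Every finitely presented group embeds in a finitely presented group with no non-trivial finite quotients \cite{bridson}, so in Section \ref{s:constr} we may take $Q$ to have unsolvable word problem. For this proof we represent the $f_i$ by fixed PL homeomorphisms of $S$ with rational data, which changes neither the homotopy type nor the simplicial volume of $M_{k,w}$. Then $M_{k,w}$ is obtained from the product of a $4g$-gon with $S\times S$ by explicit PL identifications, so a triangulation of it can be computed from $k$ and the word $w$.

By Proposition \ref{p:profinite}, the groups $\G_{k,w}$ are residually finite with completion $\wh\G_*$, and $\|M_{k,w}\|=\|M_*\|$ if $\bar w=1$. By Proposition \ref{p:volume}, $\|M_{k,w}\|\ge2k/C^2$ if $\bar w\ne1$. Suppose that the algorithm exists, and fix integers $k$ and $B$ with
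$$L\|M_*\|+L\ <\ B\ <\ \frac{2k}{LC^2}-L.$$
Then $\bar w=1$ if and only if $s(M_{k,w})<B$. This solves the word problem in $Q$, a contradiction.
\end{proof}

\end{document}
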